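\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curv}{curv}

\begin{document}
\title[Menger curvature and rectifiability of measures]{Integral Menger Curvature and Rectifiability of arbitrary measures in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

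\begin{abstract}
We prove that a locally finite Borel measure on a separable metric space, whose $n$-dimensional Menger curvature is finite at almost every point, is $n$-rectifiable exactly on the set where its upper $n$-density is positive. The measure may be non-doubling and singular with respect to Hausdorff measure. This extends the Euclidean theorems of Meurer and Goering and the one-dimensional metric theorem of Hahlomaa. We also show that $2$ is the largest exponent for which all of Meurer's proper integrands force rectifiability, and that the higher dimensional theorem announced by L\'eger, with exponent $n+1$, is nevertheless true.

The main tool is an almost monotonicity formula for a moment of the density. It also gives a dimension-free comparison of integral Menger curvature with Jones's $\beta$-numbers for all finite measures on a Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}

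The Menger curvature $c(x,y,z)$ of three points is the reciprocal of their circumradius. By a theorem of David and L\'eger \cite{Leger}, a Borel set $E\subset\R^N$ of finite length is $1$-rectifiable as soon as $c^2$ is integrable over $E^3$. Meurer introduced a class of functions of $n+2$ points, called \emph{proper integrands} (see section \ref{s:examples}), and obtained the following extension.

\begin{thm*}[{\cite[Thm.~3.5]{Meurer}}]
Let $1\le n<N$ and let $\K^2$ be a proper integrand. Every Borel set $E\subset\R^N$ with $\int_{E^{n+2}}\K^2\dd(\cH^n)^{n+2}<\infty$ is $n$-rectifiable.
\end{thm*}

For a measure $\mu$ put $\theta(x,r)=r^{-n}\mu(B(x,r))$, and let $\Theta^*(x)$ and $\Theta_*(x)$ be the upper and lower limits of $\theta(x,r)$ as $r\to0$. Goering \cite{Goering} extended Meurer's theorem to Radon measures on $\R^N$ with $0<\Theta^*<\infty$ almost everywhere. Under the assumption $0<\Theta_*\le\Theta^*<\infty$ he characterised rectifiability by a pointwise curvature condition. He noted that this assumption is stronger than the one needed for $\beta$-numbers by Edelen, Naber and Valtorta \cite{ENV}, namely $\Theta^*>0$ and $\Theta_*<\infty$. In another direction, Hahlomaa \cite{Hahlomaa} proved the theorem of David and L\'eger in metric spaces. We know of no such result for $n\ge2$.

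Here we remove both the density assumptions and the Euclidean ambient space. For points $T=(x_0,\dots,x_m)$ of a metric space $X$ let
\[
G(T):=\det\Big(\tfrac12\big[d(x_0,x_i)^2+d(x_0,x_j)^2-d(x_i,x_j)^2\big]\Big)_{1\le i,j\le m}.
\]
This is a multiple of the Cayley--Menger determinant. In Euclidean space it equals $(m!\,\cH^m(\Delta(T)))^2$, where $\Delta(T)$ is the convex hull of $T$. Our model integrand is
\[
\kappa_0(T):=\frac{|G(T)|}{(\diam T)^{(n+1)(n+2)}},\qquad T\in X^{n+2}.
\]
In $\R^N$ this is, up to a constant, an integrand of Lerman and Whitehouse \cite{LW2}, denoted by $\K_3^2$ in \cite{Meurer}. For $n=1$ we have $4\kappa_0\le c^2$ in every metric space.

A set is \emph{$(\mu,n)$-rectifiable} if countably many Lipschitz images of subsets of $\R^n$ cover it up to a $\mu$-null set. It is \emph{purely $(\mu,n)$-unrectifiable} if it meets each such image in a $\mu$-null set. We omit $\mu$ if $\mu=\cH^n$. For the model integrand our main result reads as follows. The general version, which covers all proper integrands $\K^2$, is Theorem \ref{t:main}.

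\begin{thm}\label{t:intro}
Let $\mu$ be a locally finite Borel measure on a separable metric space. Assume that for $\mu$-almost every $x$ there is an $r>0$ with
\[
\int_{B(x,r)^{n+1}}\kappa_0(x,x_1,\dots,x_{n+1})\dd\mu^{n+1}<\infty .
\]
Then $\{\Theta^*>0\}$ is $(\mu,n)$-rectifiable and $\{\Theta^*=0\}$ is purely $(\mu,n)$-unrectifiable.
\end{thm}

The second set cannot be ignored, since Lebesgue measure on $\R^N$, $N>n$, satisfies the hypothesis. The first set includes the points of infinite density, where $\mu$ is singular with respect to $\cH^n$. These are not covered by \cite{Meurer,Goering,ENV} even in $\R^N$. Rectifiability of singular measures is well understood for $n=1$ \cite{BS2}, and much less so for $n\ge2$, see \cite{BS3}.

Meurer's theorem fails for proper integrands $\K^p$ with $p>2$ (Theorem \ref{t:sharp}). L\'eger, however, announced a rectifiability theorem for a particular integrand with exponent $n+1$ \cite[Thm.~0.3]{Leger}, leaving the proof to the reader. Lerman and Whitehouse \cite{LW2} and Meurer \cite[section 3.2]{Meurer} found that their extensions of his method do not apply to this integrand. We prove his statement, and with any exponent.

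\begin{thm}\label{t:leger}
Let $2\le n<N$ and $0<p<\infty$. If $E\subset\R^N$ is a Borel set with $\cH^n(E)<\infty$ and
\[
\int_{E^{n+2}}\frac{d(x_{n+1},\aff(x_0,\dots,x_n))^p}{\diam(x_0,\dots,x_{n+1})^{p+n(n+1)}}\dd(\cH^n)^{n+2}<\infty,
\]
then $E$ is $n$-rectifiable. In particular, this conclusion holds if L\'eger's integrand
\[
\left(\frac{d(x_{n+1},\aff(x_0,\dots,x_n))}{d(x_{n+1},x_0)\cdots d(x_{n+1},x_n)}\right)^{n+1}
\]
is integrable over $E^{n+2}$.
\end{thm}

Our method also has a quantitative consequence. For a measure on a Hilbert space let
\[
\beta(x,r)^2:=\inf_P\frac1{r^n}\int_{B(x,r)}\Big(\frac{d(y,P)}r\Big)^2\dd\mu(y),
\]
where $P$ runs through the affine $n$-planes, and put $\M_0(\mu):=\int\kappa_0\dd\mu^{n+2}$.

\begin{thm}\label{t:beta}
There is a constant $C=C(n)$ such that every finite Borel measure $\mu$ on a separable Hilbert space of dimension at least $n$ satisfies
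\[
\frac1C\,\M_0(\mu)\le\int\!\!\int_0^\infty\beta(x,r)^2\,\theta(x,r)^n\frac{\dd r}r\dd\mu(x)\le C\M_0(\mu)+C\int\Theta_*^{\,n+1}\dd\mu .
\]
\end{thm}

The first inequality is elementary and close to estimates of Kolasi\'nski \cite{Kol}. Bounds of the second type were known for Ahlfors regular measures \cite{LW2}, for the scales with $\theta\ge\lambda>0$ of an upper regular measure on $\R^N$ \cite[Thm.~1.3]{Meurer}, and for planar measures of linear growth. The last case is due to Azzam and Tolsa \cite[Thm.~1.4]{AT}, who use a corona decomposition and obtain a two-sided estimate for the larger integrand $c^2$.

The proofs rest on one observation. For a measure $\nu$ on $\R^n$ and a suitable mollifier $\varphi_r$, the integral $\int(\varphi_r*\nu)^{n+2}$ increases when $r$ is halved. This integral is also the $\nu^{n+2}$-integral of a Lipschitz function of the squared distances of $n+2$ points. In that form it makes sense in any metric space, and we show that it is still monotone up to an error bounded by the curvature. Hence the density cannot drop at small scales unless curvature is spent.

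Several ingredients have earlier sources. Expanding an integer power of a mollified measure is familiar from the heat flow method \cite{BCT}. Section \ref{s:frames} is a quantitative variant of arguments from Menger's distance geometry \cite{Blum}. Averaging over well separated base points goes back to \cite{Leger,LW2,Meurer}, and the alternative between such points and a gain in density appears in \cite{AT}. That metric distortion behaves like the square of $\beta$ is the theme of \cite{Violo,FV}. Section \ref{s:construction} combines a Reifenberg type construction in the spirit of \cite{CC,DT} with a packing argument related to \cite{BS3}.

\textbf{Organisation of this work.}
Section \ref{s:prelim} derives Euclidean coordinates from small determinants. Section \ref{s:main} contains the general statement and compares integrands. In section \ref{s:density} we prove the almost monotonicity and Theorem \ref{t:beta}. Sections \ref{s:proof} and \ref{s:construction} prove the main result, and section \ref{s:leger} proves Theorem \ref{t:leger}.

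\section{Preliminaries}\label{s:prelim}

\subsection{Basic notation and linear algebra facts}
We fix integers $n\ge1$ and $\ell\ge0$ and put $k:=n+2$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $n$ and $\ell$. The space $X$ is a separable metric space, measures are Borel, and balls are closed. Hilbert spaces have dimension at least $n$. A \emph{dyadic} number is an integer power of $2$. A set is \emph{$r$-separated} if its points have mutual distances at least $r$.

The \emph{face} $T^i$ of a tuple $T$ is obtained by deleting $x_i$. The function $G$ is symmetric, and $G=1$ on single points. For $T\in X^k$ we set
\[
g(T):=|G(T)|\max_i|G(T^i)|^\ell,\qquad
\kappa(T)=\kappa_\ell(T):=\frac{g(T)}{(\diam T)^q},\qquad q:=(n+1)(n+2)+2n\ell,
\]
with $\kappa(T)=0$ if $\diam T=0$. Then $\kappa$ is homogeneous of degree $-n(n+1)$ in the metric, and $\kappa_\ell\le C\kappa_0$.

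On formal sums $\sum s_xx$ with finite support and $\sum s_x=0$, consider the bilinear form $\langle s,t\rangle=-\frac12\sum s_xt_yd(x,y)^2$. It may be indefinite. We have $\langle x-y,x-y\rangle=d(x,y)^2$, and $G(T)$ is the Gram determinant of the vectors $x_i-x_0$.

Let $a=(a_0,\dots,a_m)$ with $m\ge1$ and $G(a)\ne0$. Every $x\in X$ has a unique decomposition $x=\sum\alpha_i(x)a_i+x^\perp$ with $\sum\alpha_i(x)=1$ and $x^\perp$ orthogonal to all $a_i-a_0$. Put $R(x,y)=\langle x^\perp,y^\perp\rangle$, and let $\mathfrak q(t)=-\frac12\sum t_it_jd(a_i,a_j)^2$ on the space $\{\sum t_i=0\}$. Then
\begin{equation}\label{e:R}
\begin{gathered}
d(x,y)^2=\mathfrak q(\alpha(x)-\alpha(y))+R(x,x)+R(y,y)-2R(x,y),\\
G(a,x)=G(a)R(x,x).
\end{gathered}
\end{equation}
If $R(x,x)=R(y,y)=0$, then
\begin{equation}\label{e:exchange}
\begin{gathered}
G(a^i,x)=\alpha_i(x)^2G(a),\\
G(a^i,x,y)=-R(x,y)\big[R(x,y)G(a^i)+2\alpha_i(x)\alpha_i(y)G(a)\big].
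\end{gathered}
\end{equation}
For $G(a^i)\neq0$ this follows by taking the Schur complement with respect to the edges of $a^i$. As the identities are polynomial, they hold in general.

\begin{lem}\label{l:transition}
Let $0\le\delta\le1$ and let $f,f':S\to\R^n$ satisfy
\[
\big||f(z)-f(w)|^2-|f'(z)-f'(w)|^2\big|\le\delta r^2\qquad(z,w\in S).
\]
Assume that $\diam f(S)\le100r$ and that $f(S)$ contains the vertices of an $n$-simplex of volume at least $vr^n$. Then there is an isometry $U$ of $\R^n$ with $|f'-Uf|\le C(n,v)\delta r$ on $S$.
\end{lem}
\begin{proof}
Let $r=1$ and let both maps send the first vertex to $0$. The edge matrices $V,V'$ of the two simplices satisfy $V'^TV'=V^TV+O(\delta)$. The polar decomposition of $V'V^{-1}$ gives $V'=UV+O(\delta)$ with $U$ orthogonal. Now use $V'^Tf'(z)=V^Tf(z)+O(\delta)$.
\end{proof}

\subsection{Simplices and frames}\label{s:frames}
Points of $\R^n$ are in \emph{general position} if any $n+1$ of them are affinely independent.

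\begin{lem}\label{l:structure}
There is a constant $C_1=C_1(n)\ge2$ with the following property. Let $0<\rho\le1$ and let $Y$ be a finite $\rho$-separated metric space with $\diam Y\le4$, $\#Y\ge C_1\rho^{1-n}$ and $g=0$ on $Y^k$. Then $Y$ contains an isometric copy of $n+3$ points of $\R^n$ in general position.
\end{lem}
\begin{proof}
Let $m\in\{1,\dots,n\}$ be maximal such that $G\not\equiv0$ on $Y^{m+1}$, and let $a\in Y^{m+1}$ maximise $|G|$. If an $(m+2)$-tuple has a face with $G\ne0$, then its own determinant vanishes. This follows from the choice of $m$ if $m<n$, and from $g=0$ if $m=n$. Hence $R(x,x)=0$ on $Y$, and $|\alpha_i|\le1$ by \eqref{e:exchange}.

Divide $Y$ into at most $2^{n+1}$ classes according to the set $J=\{i:\alpha_i(x)\ne0\}$. Let $x,y$ belong to one class, with $R(x,y)\ne0$. For $i\in J$ we have $G(a^i,x)\ne0$, so $G(a^i,x,y)=0$ and
\[
\alpha_i(y)=-R(x,y)\frac{G(a^i)}{2\alpha_i(x)G(a)} .
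\]
These numbers add up to $1$. Therefore $\alpha(x)$ determines both $R(x,y)$ and $\alpha(y)$.

Distinct points in one fibre of $\alpha$ satisfy $R(x,y)=-d(x,y)^2/2\ne0$. So each fibre is equilateral, and thus has at most $m+1$ points. It follows that for each $x$ there are at most $n+1$ points $y$ in its class with $R(x,y)\ne0$. A greedy choice gives $Y'\subset Y$ with $\#Y'\ge\#Y/(2^{n+1}(n+2))$ and $R=0$ on $Y'\times Y'$.

On $Y'$ we have $d(x,y)^2=\mathfrak q(\alpha(x)-\alpha(y))$. If $\mathfrak q$ had fewer than $n$ positive eigenvalues, its positive part would map $Y'$ injectively onto a $\rho$-separated subset of a ball of radius $C$ in $\R^{n-1}$. This is impossible for large $C_1$. So $Y'$ is isometric to a subset of $\R^n$. Each hyperplane contains at most $C\rho^{1-n}$ of its points. For large $C_1$ we can therefore choose $n+3$ points in general position one after another.
\end{proof}

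\begin{dfn}\label{d:frame}
Given $\rho$, put $M:=\lceil C_1\rho^{1-n}\rceil$. A \emph{frame} is a list $Y$ of $M$ points with mutual distances in $[\rho,4]$. We write $\cE_Y$ for the sum of $g(T)$ over the sublists $T$ of $Y$ of length $k$. Given $c_0\in(0,\rho]$, we write $\cE_Y(x,y)$ for the sum of $g(T)$ over the sublists $T$ of $(Y,x,y)$ of length $k$ with $\diam T\ge c_0$.
\end{dfn}

It is essential that the next estimate is linear in $g$.

\begin{lem}\label{l:chart}
There are constants $c_0,p_0,C$, depending on $n,\ell,\rho$, such that every frame $Y\subset X$ admits a continuous map $f:X\to\R^n$ with the following properties.
\begin{enumerate}
\item[(i)] If $t\ge1$ and $x,y$ lie within distance $t$ of $Y$, then
\[
\big|d(x,y)^2-|f(x)-f(y)|^2\big|\le Ct^{p_0}\cE_Y(x,y).
\]
\item[(ii)] If $\cE_Y\le c_0$, then $f(Y)$ contains the vertices of an $n$-simplex of volume at least $c_0$.
\end{enumerate}
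If $X$ is a Hilbert space, there is also an $n$-plane $P$ with $d(x,P)^2\le Ct^{p_0}\cE_Y(x,y)$ for all $x,y,t$ as in \textup{(i)}.
\end{lem}
\begin{proof}
The distance matrices of frames form a compact set, on which $\cE_Y$ is continuous. Where $\cE_Y$ is bounded from below, we take $f=0$ and any $P$ that meets $Y$. So it suffices to prove the lemma in a small neighbourhood of a given zero of $\cE_Y$, with constants that may depend on this zero.

Let $b_0,\dots,b_{n+2}$ be the entries of $Y$ that Lemma \ref{l:structure} selects at the zero. Nearby, $a=(b_0,\dots,b_n)$ is isometric to a nondegenerate simplex $(v_0,\dots,v_n)$ in $\R^n$. Put
\[
f:=\sum\alpha_iv_i,\qquad e(z,w):=d(z,w)^2-|f(z)-f(w)|^2 .
\]
By continuity, the points $f(b_i)$ are uniformly in general position, which gives (ii). Moreover, $e(b_{n+1},b_{n+2})$ is as small as we like.

Fix $x,y$ and write $\cE=\cE_Y(x,y)$. We call a pair $z,w$ of entries of $(b_0,\dots,b_{n+2},x,y)$ \emph{controlled} if $|e(z,w)|\le Ct^C\cE$, where $C$ may increase in each of the finitely many steps below. By \eqref{e:R}, $e(z,b_i)=G(a,z)/G(a)$ for $i\le n$, so these pairs are controlled. In a Hilbert space this quotient equals $d(z,\aff a)^2$, which proves the last assertion.

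For a set $S$ of $n$ of the points $b_i$, let $h_S(z)$ be the signed distance of $f(z)$ from the hyperplane through $f(S)$.

I.\, \emph{Let $z,w$ be entries outside $S$ such that all pairs in $(S,z,w)$, except possibly $z,w$, are controlled. If $|h_S(w)|\ge c$ and $|4h_S(z)h_S(w)-e(z,w)|\ge c$, then $z,w$ is controlled.}

Write $e=e(z,w)$. If all other errors vanished, the Schur complement in $G(S,z,w)$ would have diagonal entries $h_S(z)^2$, $h_S(w)^2$ and off-diagonal entry $h_S(z)h_S(w)-e/2$. All distances involved are at most $Ct^2$, so in general
\begin{align*}
G(S,z,w)&=\tfrac14G(f(S))\,e\,\big(4h_S(z)h_S(w)-e\big)+O(t^C\cE),\\
G(S,w)&=G(f(S))h_S(w)^2+O(t^C\cE).
\end{align*}
Since $|e|\le Ct^4$, we may assume that the error terms are small. Then $G(S,w)\ge c$. Hence $\diam(S,z,w)\ge c_0$ if $c_0$ is small, and $|G(S,z,w)|\le Cg(S,z,w)\le C\cE$. This proves I.

By I, the pair $b_{n+1},b_{n+2}$ is controlled.

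II.\, \emph{The pair $x,w$ is controlled for at least one $w\in\{b_{n+1},b_{n+2}\}$. The same holds for $y$.}

The vector $u=(h_{a^i}(x))_{i\le n}$ has length at least $c$, because $\sum\alpha_i(x)=1$. The two vectors $u_w=(1/h_{a^i}(w))_{i\le n}$ span different lines, because $\alpha(b_{n+1})\ne\alpha(b_{n+2})$. So $u$ has distance at least $c$ from one of these lines. For the corresponding $w$, some component of $4u-e(x,w)u_w$ has modulus at least $c$. Thus I applies with some $S=a^i$.

III.\, \emph{Let $B$ consist of $a$ and at least one of $b_{n+1},b_{n+2}$. Let $z,w$ be entries outside $B$ such that $(B,w)$ contains all $b_i$. If all other pairs in $(B,z,w)$ are controlled, then so is $z,w$.}

Choose $i,j$ with $|\alpha_i(z)|,|\alpha_j(w)|\ge1/(n+1)$. Let $S_0$ consist of $n-1$ points of $a$ different from $b_i,b_j$, and consider the sets $S=S_0\cup\{b\}$ with $b\in B\setminus S_0$. If $n\ge2$, the corresponding hyperplanes contain the axis $\aff f(S_0)$ and have mutual angles at least $c$. The distances $d_z,d_w$ of $f(z),f(w)$ from this axis are at least $c$. If $n=1$, the hyperplanes are $c$-separated points.

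At least three of the sets $S$ satisfy $|h_S(w)|\ge c$. Indeed, if $\#B=n+2$, this holds by general position. If $\#B=n+3$, there are four sets and at most one exception.

For $n\ge2$, the product $h_S(z)h_S(w)$ has the form $\mathrm{const}+\frac12d_zd_w\cos(2\vartheta-\vartheta_0)$, where $\vartheta$ is the angle of the hyperplane about the axis. For $n=1$, it is a monic quadratic polynomial in $f(b)$. In both cases its oscillation over three separated arguments is at least $c$. So I applies to one of the three sets, and III follows.

Finally, III with $\#B=n+2$ controls the pairs left open in II. Then III with $\#B=n+3$ controls $x,y$.
\end{proof}

\section{Integral Menger curvature and rectifiability}\label{s:main}

\subsection{Main result}
\begin{dfn}
The \emph{integral Menger curvature} and the \emph{pointwise curvature} of $\mu$ are
\[
\M(\mu)=\M_\ell(\mu):=\int\kappa_\ell\dd\mu^k,\qquad
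\curv(x,r):=\int_{B(x,r)^{n+1}}\kappa_\ell(x,\cdot)\dd\mu^{n+1}.
\]
For $0<\lambda<1$, a tuple $(x_0,\dots,x_{n+1})$ of diameter $t$ is \emph{$\lambda$-dense} if $\mu(B(x_0,t/\lambda))\ge\lambda t^n$. We write $\curv^\lambda(x,r)$ for the part of the last integral that comes from $\lambda$-dense tuples.
\end{dfn}

\begin{thm}\label{t:main}
Let $\mu$ be a locally finite measure on $X$ and let $\ell\ge0$. Assume that for every $\lambda\in(0,1)$ and $\mu$-almost every $x$ there is an $r>0$ with $\curv^\lambda(x,r)<\infty$. Then:
\begin{enumerate}
\item[(i)] $\{\Theta^*>0\}$ is $(\mu,n)$-rectifiable and $\{\Theta^*=0\}$ is purely $(\mu,n)$-unrectifiable.
\item[(ii)] At $\mu$-almost every point, $\Theta_*$ and $\Theta^*$ are both zero, both infinite, or both positive and finite.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:sets}
A Borel subset $E$ of a complete separable metric space with $\M_\ell(\cH^n|_E)<\infty$ for some $\ell$ is $n$-rectifiable.
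\end{cor}

We do not assume here that $\cH^n|_E$ is $\sigma$-finite. The proof only uses that $\M_\ell(\cH^n|_{E'})$ is bounded over the compact sets $E'\subset E$ of finite measure. The next corollary is Goering's characterisation under the density assumptions of \cite{ENV}.

\begin{cor}\label{c:char}
Let $\mu$ be a Radon measure on $\R^N$ with $\Theta^*>0$ and $\Theta_*<\infty$ almost everywhere. Then $\curv(x,1)<\infty$ almost everywhere if and only if $\mu\ll\cH^n$ and $\R^N$ is $(\mu,n)$-rectifiable.
\end{cor}

\subsection{Examples of admissible integrands}\label{s:examples}
A proper integrand $\K^p$, $p>1$, in the sense of \cite[Def.~3.1]{Meurer} is a nonnegative measurable function on $(\R^N)^k$ that is translation invariant, homogeneous of degree $-n(n+1)$, and satisfies the following bound for some $c_\K,l\ge1$. If $A\ge1$, the points $x_0,\dots,x_n,w$ lie in a ball of radius $At$, and all heights of $\Delta(x_0,\dots,x_n)$ are at least $t/A$, then
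\[
\Big(\frac{d(w,\aff(x_0,\dots,x_n))}t\Big)^p\le c_\K A^lt^{n(n+1)}\K^p(x_0,\dots,x_n,w).
\]

Let $p\le2$ and let $T$ be a nondegenerate tuple of diameter $1$. Order it so that $\gamma=G(x_0,\dots,x_n)\le1$ is maximal among the faces. The heights of this face are at least $\gamma^{1/2}$. The height $h\le1$ of the last vertex satisfies $h^p\ge h^2\ge G(T)$. Hence $c_\K\K^p(T)\ge\gamma^{l/2}G(T)$, and the symmetrisation of $\K^p$ dominates a multiple of $\kappa_\ell$ for $\ell\ge l/2$.

Thus Theorem \ref{t:main} and Corollary \ref{c:sets} apply to all proper integrands with $p\le2$, and they contain the rectifiability theorems of Meurer, Goering and Hahlomaa quoted in the introduction. This range of exponents is optimal. The example below is in the spirit of \cite[section 20]{DS}.

\begin{thm}\label{t:sharp}
There is a compact purely $n$-unrectifiable set $E\subset\R^{n+1}$ with $0<\cH^n(E)<\infty$ such that, for every $p>2$, the proper integrand
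\[
\K^p(T)=\Big(\frac{\cH^{n+1}(\Delta(T))}{(\diam T)^{n+1}}\Big)^p(\diam T)^{-n(n+1)}
\]
is integrable over $E^k$.
\end{thm}
\begin{proof}
Let $w(t)=\sum_{j\ge1}j^{-1/2}2^{-j}\cos(2^jt)$, with partial sums $w_j$. We have $|w-w_j|\le j^{-1/2}2^{-j}$ and $|w_j''|\le Cj^{-1/2}2^j$. So over $[t-2^{-j},t+2^{-j}]$ the graph of $w$ lies within $Cj^{-1/2}2^{-j}$ of a line of slope $w_j'(t)$.

The sequence $w_j'(t)$ diverges for almost every $t$, since it comes from a lacunary series whose coefficients are not square summable \cite[Ch.~V, \S6]{Zyg}. The sets where it tends to $+\infty$ and to $-\infty$ are invariant under a dense group of translations, and they are disjoint mirror images. Hence both are null. As $w'_{j+1}-w'_j\to0$, there is a Borel set $D\subset[0,1]$ of full measure on which the directions of the lines do not converge.

The set $\{(t,y,w(t)):t\in D,\ y\in[0,1]^{n-1}\}$ has positive $\cH^n$-measure. By \cite{Howroyd} and the upper density bound \cite[2.10.19]{Federer}, it contains a compact set $E$ of positive measure with $\cH^n(E\cap B(x,r))\le Cr^n$ for all balls. Suppose that a $C^1$ hypersurface met $E$ in positive measure. At a density point of the intersection the approximating planes would converge to the tangent plane, contrary to the choice of $D$. So $E$ is purely unrectifiable. Finally, the tuples with diameter in $(2^{-j-1},2^{-j}]$ contribute at most $C(n,p)j^{-p/2}$ to the integral.
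\end{proof}

\section{Densities and $\beta$-numbers}\label{s:density}
All measures in this section are finite.

\subsection{Two kernels}
A \emph{kernel} is a Lipschitz function of the squared distances of a $k$-tuple that vanishes if the diameter exceeds $\frac12$. It can be evaluated in any metric space. For a kernel $K$, we write $K_r$ for $r^{-n(n+1)}$ times the value of $K$ in the metric $d/r$.

\begin{lem}\label{l:kernel}
There are a dyadic number $c_1<1$ and a symmetric kernel $K\ge c\one_{\{\diam\le2c_1\}}$, both depending only on $n$, such that for every dyadic $L\ge2$ there is a kernel $H$ with
\begin{enumerate}
\item[(i)] $\int H\dd\nu^k=\int(K_{1/L}-K)\dd\nu^k$ for every measure $\nu$ on $X$,
\item[(ii)] $\int H(x_0,\cdot)\dd\nu^{n+1}\ge0$ for every measure $\nu$ on $\R^n$ and every $x_0\in\R^n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\eta$ be a smooth radial probability density supported in $B(0,\frac18)\subset\R^n$, and write $\eta_s=s^{-n}\eta(\cdot/s)$. The infinite convolution $\varphi=\eta_{1/2}*\eta_{1/4}*\cdots$ has the same properties. It satisfies $\varphi=\psi*\varphi_{1/L}$ with $\psi=\eta_{1/2}*\dots*\eta_{1/L}$. For points of $\R^n$ define
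\begin{align*}
K(T)&=\int\prod_{j=0}^{n+1}\varphi(z-x_j)\dd z,\\
H(T)&=\sum_{i=0}^n(i+1)\iint\psi(z-w)\prod_{j<i}\varphi(z-x_j)\prod_{i\le j<n}\varphi_{1/L}(w-x_j)\\
&\hspace{4cm}\times\prod_{j=n}^{n+1}\big[\varphi_{1/L}(w-x_j)-\varphi(z-x_j)\big]\dd w\dd z .
\end{align*}
Integration in $x_n$ and $x_{n+1}$ produces a square. Since $n\ge1$, this gives (ii).

Let $u=(\varphi_{1/L}*\nu)(w)$ and $v=(\varphi*\nu)(z)$, and integrate the identity
\[
(u-v)^2\sum_{i=0}^n(i+1)v^iu^{n-i}=u^k-v^k-kv^{k-1}(u-v)
\]
against $\psi(z-w)\dd w\dd z$. The last term drops out, and we obtain (i) on $\R^n$. By polarisation, the symmetrisation $\operatorname{Sym}H$ equals $K_{1/L}-K$ on $(\R^n)^k$.

Both functions are smooth, invariant under isometries, and zero if the diameter exceeds $\frac14$. By a theorem of Schwarz \cite{Schwarz}, a smooth function that is invariant under a compact orthogonal group is a smooth function of any finite set of generators of the invariant polynomials. For $O(n)$ acting on the vectors $x_i-x_0$, the inner products are such generators. So $K$ and $H$ are restrictions of smooth functions of the squared distances, and a cut-off turns these into kernels.

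We replace $K$ by the symmetrisation of its positive part, and then $H$ by $H+K_{1/L}-K-\operatorname{Sym}H$. This changes nothing on $\R^n$ and gives (i) on $X$. The lower bound for $K$ follows from its continuity and its positivity at diameter $0$.
\end{proof}

We now fix a small dyadic number $\rho=\rho(n)\le c_1/8$, and put $L:=c_1/\rho$. We only need $M\rho^n\le(C_1+1)\rho$ to be smaller than certain constants that do not depend on $\rho$. This is used once in Theorem \ref{t:step} and once in section \ref{s:packing}. From now on, $M$, $c_0$ and $H$ are fixed as well. We set
\[
I_\mu(r):=\int K_r\dd\mu^k,\qquad
\M(\mu;r):=\int_{\{\diam T\ge c_0r\}}\frac r{\diam T}\,\kappa(T)\dd\mu^k(T).
\]

\subsection{Random frames}
\begin{lem}\label{l:average}
Let $\nu$ be a measure and $m(x):=\nu(B(x,1))$. Assume that $\nu(B(x,\rho))\le m(x)/(16M)$ for $\nu$-almost all $x$. Then there is a function $\eps\ge0$ with $\int\eps\dd\nu\le C\M(\nu;1)$ and the following property. For $\nu$-almost every $x_0$ there are a frame $Y$ and $t\ge1$ such that $B(x_0,\frac12)$ lies within distance $t$ of $Y$ and
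\begin{equation}\label{e:eps}
t^{p_0}\int_{B(x_0,1/2)^{n+1}}\sum_{0\le i<i'\le n+1}\cE_Y(x_i,x_{i'})\dd\nu^{n+1}(x_1,\dots,x_{n+1})\le\eps(x_0).
\end{equation}
\end{lem}
\begin{proof}
We only consider points with $m>0$. Let $D(x)=\{y\in B(x,1):m(y)\le4m(x)\}$, and call $x$ \emph{good} if $\nu(D(x))\ge m(x)/2$. Start a random walk at $x_0$. At a good point it stops. From any other point $x$ it jumps to a point of $B(x,1)\setminus D(x)$, chosen according to the normalised restriction of $\nu$. Since $m$ is bounded, the walk stops after a finite number $j$ of jumps, at a point $z$ with
\[
d(x_0,z)\le j,\qquad m(z)\ge4^jm(x_0).
\]

Let $Y$ consist of $M$ independent points of $D(z)$, again chosen according to $\nu$, and put $t=j+2$. Almost every $y\in D(z)$ satisfies $\nu(B(y,\rho))\le\nu(D(z))/(2M)$. Hence $Y$ is a frame with probability at least $2^{-M}$. The formula for $\cE_Y(x,y)$ makes sense for any list $Y$, and we define $\eps(x_0)$ as $2^M$ times the expectation of the left-hand side of \eqref{e:eps}. Then \eqref{e:eps} holds for some frame.

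To estimate $\int\eps\dd\nu$, fix $j$ and the positions of a sublist $T$ of $(Y,x_i,x_{i'})$. Integrating out all other variables leaves a measure in $T$. We claim that this measure is at most $C2^{-j}\nu^k$. Let $u\ge1$ be the number of entries of $T$ that come from $Y$. Given $x_0$ and the walk, their joint density is at most $(2/m(z))^u\le(2\cdot4^{-j}/m(x_0))^u$.

1.\ Case: $T$ contains $x_0$. Then $u$ of the variables $x_1,\dots,x_{n+1}$ do not occur in $T$. They contribute at most $m(x_0)^u$, and the claim follows.

2.\ Case: $T$ contains some $x_h$ with $h\ge1$, but not $x_0$. Then $u-1$ of these variables do not occur. The density is at most
\[
C4^{-j}\int_{B(x_h,1/2)}m(x_0)^{-1}\dd\nu(x_0)\le C4^{-j},
\]
because $B(x_h,\frac12)\subset B(x_0,1)$ in this integral.

3.\ Case: $T$ is a sublist of $Y$. After integration in $x_1,\dots,x_{n+1}$, the walk starts from a measure bounded by $\omega=m^{n+1}\nu$. One jump transports the part of $\omega$ that has not stopped to a measure whose $\nu$-density at $y$ is at most
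\[
\int_{B(y,1)\cap\{m<m(y)/4\}}2m(x)^n\dd\nu(x)\le\tfrac12m(y)^{n+1}.
\]
So the distribution of $z$ is at most $2^{-j}\omega$. If $y$ is an entry of $T$, then $z\in B(y,1)$ and $m(z)\ge m(y)/4$. Hence the density of $T$ is at most
\[
2^{-j}\int_{B(y,1)\cap\{m\ge m(y)/4\}}m(z)^{n+1}\Big(\frac2{m(z)}\Big)^{n+2}\dd\nu(z)\le C2^{-j}.
\]

This proves the claim. Since $\diam T\le j+2$, we have $g(T)\le(j+2)^{q+1}\kappa(T)/\diam T$. The lemma follows by summation over $j$.
\end{proof}

\subsection{Almost monotonicity}
If $X$ is a Hilbert space, let $\cB_\mu(r):=\int\beta(x,r)^2\theta(x,r)^n\dd\mu(x)$. Otherwise let $\cB_\mu:=0$.

\begin{thm}\label{t:step}
For every measure $\mu$ and every $r>0$,
\[
I_\mu(r)+c\,\cB_\mu(r/2)\le I_\mu(r/L)+C\M(\mu;r).
\]
\end{thm}
\begin{proof}
By scaling we may take $r=1$. Let $\Psi=K_{1/L}-K-\one_{\{\diam\le1\}}$. We minimise $\int\Psi\dd\nu^k$ over all $\nu=w\mu$ with $0\le w\le1$. A minimiser $\nu$ exists, because weak-$*$ convergence of $w$ in $L^\infty(\mu)$ implies weak-$*$ convergence of $w^{\otimes k}$.

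Comparing $\nu$ with $(1-t\one_S)\nu$ for Borel sets $S$ and letting $t\downarrow0$, we get $\int\Psi(x,\cdot)\dd\nu^{n+1}\le0$ for $\nu$-almost all $x$. Therefore
\[
c\,L^{n(n+1)}\nu(B(x,\rho))^{n+1}\le C\nu(B(x,1))^{n+1},
\]
that is, $\nu(B(x,\rho))\le C\rho^n\nu(B(x,1))$. Here $C$ does not depend on $\rho$. By the choice of $\rho$, Lemma \ref{l:average} applies to $\nu$.

Given $x_0$, take the frame from that lemma and the map $f$ from Lemma \ref{l:chart}. By Lemma \ref{l:kernel} (ii), the integral of $H(f(x_0),\dots,f(x_{n+1}))$ over $B(x_0,\frac12)^{n+1}$ is nonnegative. Since $H$ is Lipschitz in the squared distances, we obtain $\int H(x_0,\cdot)\dd\nu^{n+1}\ge-C\eps(x_0)$. Lemma \ref{l:kernel} (i) and the minimality of $\nu$ now give
\begin{equation}\label{e:gain}
I_\mu(1/L)-I_\mu(1)\ge(\mu^k-\nu^k)\{\diam\le1\}-C\M(\mu;1).
\end{equation}

It remains to bound $\cB_\mu(\frac12)$ in a Hilbert space. Write $B_x=B(x,\frac12)$ and $b_\mu(x)=\inf_P\int_{B_x}d(y,P)^2\dd\mu(y)$. It suffices to consider planes that meet $B_x$, and for these $d(y,P)\le1$ on $B_x$. Hence $\mu(B_x)-b_\mu(x)\ge\nu(B_x)-b_\nu(x)\ge0$, and so
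\begin{align*}
\int b_\mu\,\mu(B_x)^n\dd\mu-\int b_\nu\,\nu(B_x)^n\dd\nu
&\le\int\mu(B_x)^{n+1}\dd\mu-\int\nu(B_x)^{n+1}\dd\nu\\
&\le(\mu^k-\nu^k)\{\diam\le1\}.
\end{align*}
The last assertion of Lemma \ref{l:chart} gives $b_\nu(x)\nu(B_x)^n\le C\eps(x)$. Together with \eqref{e:gain} this proves the theorem.
\end{proof}

The next result allows us to stop at a different scale at each point.

\begin{thm}\label{t:stop}
Let $r>0$ and let $s:X\to(0,r]$ be a Borel function. Then
\[
\frac{\mu^k\{\diam\le r\}}{r^{n(n+1)}}\le C\int\theta(x,s(x))^{n+1}\dd\mu(x)+C\int_{\{\diam T\ge c_0s(x_0)\}}\kappa\dd\mu^k .
\]
In particular,
\begin{equation}\label{e:sup}
\sup_{r>0}\frac{\mu^k\{\diam\le r\}}{r^{n(n+1)}}\le C\int\Theta_*^{\,n+1}\dd\mu+C\M(\mu).
\end{equation}
\end{thm}
\begin{proof}
By restriction and monotone convergence we may assume that $\inf s>0$. Put $r_j=L^{-j}r/c_1$ and $\mu_j=\mu|_{\{s<r_j\}}$. Then $\mu_0=\mu$, and $\mu_j=0$ for large $j$. The left-hand side is at most $CI_\mu(r_0)$. By Theorem \ref{t:step} and the symmetry of $K$,
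\[
I_{\mu_j}(r_j)\le I_{\mu_{j+1}}(r_{j+1})+C\int_{\{r_{j+1}\le s<r_j\}}\theta(x,r_{j+1})^{n+1}\dd\mu+C\M(\mu_j;r_j).
\]
In the integral we have $\theta(x,r_{j+1})\le L^n\theta(x,s(x))$. The tuples in the last term satisfy $\diam T\ge c_0r_j>c_0s(x_0)$, and their weights $r_j/\diam T$ have a bounded sum. Summation over $j$ gives the first claim.

For \eqref{e:sup}, let $s(x)$ be the largest dyadic number $s\le r$ with $\theta(x,s)\le2^n\Theta_*(x)+\delta$, and let $\delta\to0$.
\end{proof}

\subsection{$\beta$-numbers and integral Menger curvature}
\begin{lem}\label{l:converse}
Let $X$ be a Hilbert space, $S\subset X$ a Borel set and $r>0$. Then
\[
\int_{\{x_0\in S,\ r/2<\diam T\le r\}}\kappa_0\dd\mu^k\le C\int_{\{d(z,S)\le r\}}\beta(z,2r)^2\theta(z,2r)^n\dd\mu(z).
\]
\end{lem}
\begin{proof}
Let $P$ be an $n$-plane. The linear map on $\R^{n+1}$ with columns $x_i-x_0$ sends some unit vector to a vector orthogonal to $P$. This bounds its least singular value, and we get $G(T)\le Cr^{2n}\sum_id(x_i,P)^2$.

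Use this with a nearly optimal plane $P_z$ for $\beta(z,2r)$, and average over $z\in B(x_0,r)$ with respect to $\mu$. In the term with index $i$, integrate first over the vertices other than $x_0$ and $x_i$. This cancels the normalising factor $\mu(B(x_0,r))^{-1}$. Since $B(x_0,r)\subset B(z,2r)$, each term is at most
\[
Cr^{-n^2-n-2}\int_{\{d(z,S)\le r\}}\mu(B(z,2r))^n\int_{B(z,2r)}d(y,P_z)^2\dd\mu(y)\dd\mu(z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:beta}]
For the first inequality, integrate Lemma \ref{l:converse} with $S=X$ against $\mathrm dr/r$. For the second, Theorem \ref{t:step} and \eqref{e:sup} give
\[
\sum_{j\in\mathbb Z}\cB_\mu(L^jr)\le C\sup_{t>0}I_\mu(t)+C\M(\mu)\le C\int\Theta_*^{\,n+1}\dd\mu+C\M(\mu).
\]
Now integrate over $1\le r\le L$ against $\mathrm dr/r$. This proves the second inequality with any $\M_\ell$ in place of $\M_0$.
\end{proof}

\section{Proof of the main result}\label{s:proof}
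In this section we reduce Theorem \ref{t:main} to Theorem \ref{t:param}, a statement about nets in which no measure occurs.

\subsection{Reduction to positive lower density}
The first lemma is standard, cf.\ \cite{BS1}.

\begin{lem}\label{l:packing}
Assume that $\sum r_i^n\le A$ for every disjoint family of balls $B(x_i,r_i)$ with $x_i\in S$ and $r_i\le1$. Then, for every measure $\nu$, the points of $S$ at which $\nu$ has lower density $0$ form a $\nu$-null set.
\end{lem}
\begin{proof}
At each such point choose $r\le1$ with $\nu(B(x,5r))\le\delta r^n$. By the $5r$-covering lemma, the set has outer measure at most $\delta A$. Let $\delta\to0$.
\end{proof}

\begin{lem}\label{l:drop}
Let $\mu$ be finite, $0<\lambda<\Lambda$ and $R>0$. Put $\lambda'=c_2\min\{\lambda,1\}$, where $c_2$ is a small constant. Let $S(\lambda,\Lambda,R)$ be the set of all $x$ with $\curv^{\lambda'}(x,4R)\le\lambda^{n+1}$ for which there are dyadic radii $s\le r\le R$ with $\theta(x,s)\le\lambda$ and $\theta(x,r)\ge\Lambda$. Then
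\[
\mu(S(\lambda,\Lambda,R))\le C\frac\lambda\Lambda\,\mu(X).
\]
\end{lem}
\begin{proof}
Choose such a radius $r(x)$ for each $x\in S=S(\lambda,\Lambda,R)$. Selecting in order of decreasing radius, we find disjoint balls $B(x_i,r_i)$, $r_i=r(x_i)$, such that every $B(x,r(x))$ meets one of them with $r_i\ge r(x)$. Hence $S$ is covered by the sets
\[
S_i=\{x\in S\cap B(x_i,2r_i):\theta(x,s)\le\lambda\text{ for some dyadic }s\le r_i\}.
\]
For $x\in S_i$ let $s(x)$ be the largest such $s$. We have $\theta(x,r)>\lambda$ for all dyadic $r\in(s(x),r_i]$, and $\theta(x,3r_i)\ge3^{-n}\lambda$. Every $t\in[c_0s(x),4r_i]$ is comparable to one of these radii. So, if $c_2$ is small, every tuple in $S_i$ with $\diam T\ge c_0s(x_0)$ is $\lambda'$-dense for $\mu$.

Theorem \ref{t:stop}, applied to $\mu|_{S_i}$ with radius $4r_i$, now gives
\[
r_i^{-n(n+1)}\mu(S_i)^{n+2}\le C\lambda^{n+1}\mu(S_i).
\]
Thus $\mu(S_i)\le C\lambda r_i^n\le C\lambda\Lambda^{-1}\mu(B(x_i,r_i))$, and we sum over $i$.
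\end{proof}

\begin{cor}\label{c:density}
Let $\mu$ be finite and satisfy the hypothesis of Theorem \ref{t:main}. Then for almost every $x$ with $\Theta^*(x)>0$ we have $\curv(x,r)<\infty$ for some $r>0$, and there is a number $A=A(x)$ with
\begin{equation}\label{e:A}
\theta(x,s)\ge1/A,\qquad\theta(x,r)\le A\,\theta(x,s)^2\qquad\text{for all }0<s\le1,\ r\ge s.
\end{equation}
\end{cor}
\begin{proof}
Fix $\Lambda>0$. For each $\lambda<\Lambda$, almost every point of $\{\Theta_*=0,\ \Theta^*>2^n\Lambda\}$ lies in $S(\lambda,\Lambda,R)$ for all small $R$. So this set has measure at most $C\lambda\Lambda^{-1}\mu(X)$, and it is null. Hence $\Theta_*>0$ almost everywhere on $\{\Theta^*>0\}$, which gives the first inequality. At such a point all small tuples are $\lambda$-dense for some rational $\lambda$. Therefore $\curv(x,4R)<\infty$ for some dyadic $R$.

For fixed $R$ we have $\sum_j\mu(S(2^j,4^j,R))<\infty$. By the Borel--Cantelli lemma, almost every $x$ with $\curv(x,4R)<\infty$ has the following property for all large $j$: if $s\le r\le R$ are dyadic and $\theta(x,s)\le2^j$, then $\theta(x,r)<4^j$. Since $\theta(x,r)$ is bounded for $r\ge R$, the second inequality follows from this property and the first inequality.
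\end{proof}

\subsection{Reduction to nets with small determinants}
A \emph{system of nets} for $Q\subset X$ consists of finite $\frac r2$-separated sets $Z(r)\subset X$, one for each dyadic $r\le1$, such that $Q$ lies within distance $2r$ of $Z(r)$. Given a dyadic number $\sigma<1$, we set
\begin{gather*}
W(x,r):=\big(Z(r)\cup Z(\sigma^2r)\cup Z(\sigma^3r)\big)\cap B(x,20r),\\
\gamma(x,r):=r^{n(n+1)-q}\sum_{T\in W(x,r)^k}g(T).
\end{gather*}
The number $\gamma(x,r)$ is the sum of the values of $g$ in the metric $d/r$.

\begin{thm}\label{t:param}
There are $\sigma$ and $\eps_0>0$, depending only on $n$ and $\ell$, with the following property. Let $r_0\le1$ be dyadic, let $\diam Q\le r_0$, and assume that $Q$ has a system of nets with
\[
\sum_{r\le r_0\ \mathrm{dyadic}}\gamma(x,r)\le\eps_0\qquad\text{for all }x\in Q.
\]
Then $Q$ is a Lipschitz image of a subset of $\R^n$.
\end{thm}

We prove this in section \ref{s:construction}.

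\begin{proof}[Proof of Theorem \ref{t:main}]
Restricting $\mu$ to countably many open sets, we may assume that it is finite. Assertion (ii) follows from \eqref{e:A}. A Lipschitz image of a bounded subset of $\R^n$ satisfies the assumption of Lemma \ref{l:packing}, so $\{\Theta^*=0\}$ is purely unrectifiable.

By Corollary \ref{c:density}, almost all of $\{\Theta^*>0\}$ is a countable union of Borel sets $X'$ such that $\M(\mu|_{X'})<\infty$ and $A(x)$ is bounded on $X'$. Such a set satisfies the assumption of Lemma \ref{l:packing}. Hence $\mu|_{X'}$ has positive lower density almost everywhere. We replace $\mu$ by $\mu|_{X'}$ and apply Corollary \ref{c:density} again. It now suffices to treat a Borel set $S$ on which \eqref{e:A} holds with a fixed $A$, under the assumption $\M(\mu)<\infty$. Constants may depend on $A$ for the rest of this proof.

For each dyadic $r\le1$ take a maximal $r$-separated subset of $S$. It is finite by \eqref{e:A}. For each of its points $a$ choose a random point of $B(a,r/4)$, according to the normalised restriction of $\mu$. Let all these choices be independent. The chosen points form a system of nets $Z(r)$ for $S$.

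Tuples with a repeated point do not contribute to $\gamma(x,r)$. Consider $k$ different random points of $Z(r)\cup Z(\sigma^2r)\cup Z(\sigma^3r)$, drawn from balls $B_i=B(a_i,s_i)$. They can contribute only if $x\in B':=\bigcap B(a_i,21r)$. By \eqref{e:A},
\[
r^{-n}\mu(B')\le C\min_i\theta(a_i,s_i)^2\le C\prod_{i=0}^{n+1}\theta(a_i,s_i)\le Cr^{-nk}\prod_{i=0}^{n+1}\mu(B_i).
\]
The balls belonging to one net are disjoint. Therefore
\[
\mathbb E\int\gamma(x,r)\dd\mu(x)\le C\int_{\{\diam T\le40r\}}\Big(\frac{\diam T}r\Big)^q\kappa(T)\dd\mu^k(T).
\]
The sum of the right-hand side over all dyadic $r$ is at most $C\M(\mu)$. So there is a choice of nets with $\sum_r\gamma(x,r)<\infty$ almost everywhere. Almost all of $S$ is then a countable union of sets $Q$ as in Theorem \ref{t:param}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sets}]
For a Borel set $E'$ of finite measure, $\cH^n|_{E'}$ satisfies $0<\Theta^*\le C$ almost everywhere \cite[2.10.19]{Federer}. If $E'\subset E$ is such a set, compact and of diameter at most $1$, then \eqref{e:sup} gives
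\[
\cH^n(E')^{n+2}\le C\cH^n(E')+C\M(\cH^n|_E).
\]
By Howroyd's theorem \cite{Howroyd}, the $\cH^n$-measure of a Borel set in a complete separable metric space is the supremum of the measures of its compact subsets of finite measure. Hence $\cH^n|_E$ is locally finite, and Theorem \ref{t:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:char}]
If the curvature is finite, Theorem \ref{t:main} gives rectifiability and $\Theta^*<\infty$ almost everywhere, hence $\mu\ll\cH^n$. Conversely, a rectifiable measure $\mu\ll\cH^n$ has positive and finite density almost everywhere. For such measures, the finiteness of the pointwise curvature with $\ell=0$ follows from results of Tolsa \cite{Tolsa} and Kolasi\'nski \cite{Kol}, as recorded in \cite[section 1]{Goering}. It remains to recall that $\kappa_\ell\le C\kappa_0$.
\end{proof}

\section{Construction of the Lipschitz map}\label{s:construction}
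We prove Theorem \ref{t:param} by constructing a map $Q\to\R^n$ that shrinks distances at most by a constant factor. As long as frames are available, we glue the maps from Lemma \ref{l:chart}. Where they are not, the set is so sparse that its pieces can be placed side by side.

\subsection{Gluing the charts}
A point $x\in Q$ is \emph{rich at $r$} if $Z(\sigma^2r)\cap B(x,2r)$ contains $M$ points that are $\rho r$-separated. These points form a frame for the metric $d/r$.

We rescale so that $r_0=1$, and write $r_j=\sigma^j$, $Z_j=Z(r_j)$ and $\gamma_j(x)=\gamma(x,r_j)$. Let $Q_j$ be the set of points of $Q$ that are rich at $r_0,\dots,r_j$. Let $s(x)$ be the largest $r_j$ at which $x$ is not rich, and $s(x)=0$ if there is none.

\begin{lem}\label{l:glue}
For suitable $\sigma$ and $\eps_0$ there is a map $F:Q\to B(0,2)\subset\R^n$ such that
\[
|F(x)-F(y)|\ge\tfrac12d(x,y)\qquad\text{whenever }d(x,y)>\max\{s(x),s(y)\},
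\]
provided that $Q_0=Q$.
\end{lem}
\begin{proof}
We choose first $\sigma\le\min\{\rho,\frac1{100}\}$, then a large constant $C_*$, and finally $\eps_0$. The constants $c,C$ and those in $O(\cdot)$ depend on none of them.

For $x\in Q_j$, Lemma \ref{l:chart} gives a map $f_{x,j}:X\to\R^n$ with
\begin{equation}\label{e:chart}
\big|d(z,w)^2-|f_{x,j}(z)-f_{x,j}(w)|^2\big|\le C\gamma_j(x)r_j^2\qquad(z,w\in W(x,r_j)).
\end{equation}
It sends some $n+1$ points of $Z_{j+2}\cap B(x,2r_j)$ to a simplex of volume at least $c_0r_j^n$. Put
\[
e_j(x):=C_*\sum_{i\le j}2^{i-j}\gamma_i(x).
\]
Then $e_{j+1}=\frac12e_j+C_*\gamma_{j+1}$ and $\sum_je_j\le2C_*\eps_0$. Each $e_j$ takes only finitely many values.

I.\, \emph{There are maps $F_j:Z_{j+2}\to\R^n$ and, for $x\in Q_j$, affine maps $A_{x,j}$ of $\R^n$ with}
\begin{equation}\label{e:ind}
\begin{gathered}
|F_j-A_{x,j}f_{x,j}|\le e_j(x)r_j\quad\text{on }Z_{j+2}\cap B(x,12r_j),\\
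\dist(DA_{x,j},O(n))\le C\sum_{i<j}e_i(x).
\end{gathered}
\end{equation}
In particular, $\|DA_{x,j}\|\le2$ for small $\eps_0$.

For $j=0$ let $F_0=f_{x',0}$, where $x'$ minimises $\gamma_0$ on $Q$. By Lemma \ref{l:transition}, \eqref{e:ind} holds with isometries $A_{x,0}$.

Assume \eqref{e:ind} for $j$. For each $a\in Z_j$ with $Q_j\cap B(a,5r_j)\ne\emptyset$, let $x_a$ minimise $e_j$ on this set, and write $f_a=f_{x_a,j}$ and $A_a=A_{x_a,j}$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,9]$ and $\chi=0$ on $[16,\infty)$. Define
\[
F_{j+1}(z):=\frac{\sum_a\chi(d(z,a)^2/r_j^2)\,A_af_a(z)}{\sum_a\chi(d(z,a)^2/r_j^2)},
\]
and $F_{j+1}(z):=0$ where the denominator vanishes.

Fix $x\in Q_{j+1}$. Write $f=f_{x,j}$, $A=A_{x,j}$, $e=e_j(x)$, $\delta=e/C_*$ and $Z'=Z_{j+3}\cap B(x,12r_{j+1})$. On $Z'$ the denominator is at least $1$, and only points $a\in Z_j\cap B(x,5r_j)$ contribute. From now on $a$ denotes such a point. By \eqref{e:chart}, $f$ maps these points injectively to an $\frac{r_j}4$-separated set of diameter at most $11r_j$. So there are at most $C$ of them. The choice of $x_a$ gives $e_j(x_a)\le e$. Hence both $\gamma_j(x)$ and $\gamma_j(x_a)$ are at most $\delta$.

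We have $B(x,2r_j)\subset B(x_a,12r_j)$. Lemma \ref{l:transition} gives isometries $U_a$ with $f_a=U_af+O(\delta r_j)$ on $W(x,r_j)\cap B(x,2r_j)$. Put $A_a'=A_aU_a$. By \eqref{e:ind} for $x$ and $x_a$, we have $|A'_a-A|\le Cer_j$ at the vertices of the simplex belonging to $f$. Therefore
\[
|A_a'-A|+r_j\|DA'_a-DA\|\le Cer_j
\]
within distance $10r_j$ of this simplex.

Choose $z'\in Z_{j+3}\cap B(x,2r_{j+3})$. For small $\eps_0$, the ball $B'=B(f(z'),30r_{j+1})$ contains $f(Z')$, and the denominator of
\[
\Phi(u):=\frac{\sum_a\chi(|u-f(a)|^2/r_j^2)\,A'_a(u)}{\sum_a\chi(|u-f(a)|^2/r_j^2)}
\]
is at least $1$ on $B'$. Hence
\[
|\Phi-A|+r_j\|D\Phi-DA\|+r_j^2\|D^2\Phi\|\le Cer_j\quad\text{on }B'.
\]
By \eqref{e:chart}, the weights in $F_{j+1}(z)$ and in $\Phi(f(z))$ differ by $O(\delta)$. Both sets of weights add up to $1$. Thus
\begin{equation}\label{e:compare}
F_{j+1}=\Phi f+O(\delta r_j)=Af+O(er_j)\qquad\text{on }Z'.
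\end{equation}
Let $A'$ be the first order Taylor polynomial of $\Phi$ at $f(z')$. Then $|F_{j+1}-A'f|\le C(\sigma^2e+\delta)r_j$ on $Z'$.

The set $Z'$ contains the $n+1$ points belonging to $f_{x,j+1}$. Lemma \ref{l:transition} at scale $r_{j+1}$ gives an isometry $U$ with
\[
|f-Uf_{x,j+1}|\le C(\sigma^{-2}\delta+\gamma_{j+1}(x))r_{j+1}\quad\text{on }Z'.
\]
We set $A_{x,j+1}=A'U$. The second estimate in \eqref{e:ind} persists, because $\|DA'-DA\|\le Ce$. On $Z'$ we get
\[
|F_{j+1}-A_{x,j+1}f_{x,j+1}|\le C\Big(\sigma e+\frac e{\sigma^2C_*}+\gamma_{j+1}(x)\Big)r_{j+1}\le e_{j+1}(x)r_{j+1},
\]
if $C\sigma\le\frac14$ and $C_*\ge4C\sigma^{-2}$. This proves I.

II.\, \emph{Definition of $F$.} For $x\in Q$ choose $z_j(x)\in Z_{j+2}\cap B(x,2r_{j+2})$. If $\eps_0$ is small, then \eqref{e:chart}, \eqref{e:ind} and \eqref{e:compare} give
\[
|F_{j+1}(z_{j+1}(x))-F_j(z_j(x))|\le10r_{j+2}\qquad(x\in Q_{j+1}).
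\]
Let $F(x)=F_j(z_j(x))$ for the last $j$ with $x\in Q_j$. If there is no last $j$, take the limit. Then $|F(x)-F_j(z_j(x))|\le20r_{j+2}$ on $Q_j$.

Let $x,y\in Q_j$ with $d(x,y)\le r_j$. Both $z_j(x)$ and $z_j(y)$ lie in $B(x,2r_j)$. For small $\eps_0$, \eqref{e:chart} and \eqref{e:ind} imply
\[
\big||F(x)-F(y)|-d(x,y)\big|\le50r_{j+2}\le\tfrac12r_{j+1}.
\]
With $j=0$ we see that $F(Q)\subset B(0,2)$ after a translation. If $d(x,y)>\max\{s(x),s(y)\}$, choose $j$ with $r_{j+1}<d(x,y)\le r_j$. Then $x,y\in Q_j$, and the required lower bound follows.
\end{proof}

\subsection{Packing the remaining pieces}\label{s:packing}
\begin{proof}[Proof of Theorem \ref{t:param}]
We keep the normalisation $r_0=1$.

\emph{Claim.} There is a partition of $Q$ into pieces $Q^\alpha$, together with balls $D^\alpha\subset B(0,1)\subset\R^n$ of radii $t_\alpha\le\frac12$, such that $t_\alpha$ is dyadic or zero, $\diam Q^\alpha\le t_\alpha$, and
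\begin{equation}\label{e:sep}
\dist(D^\alpha,D^{\alpha'})\ge c\,d(y,y')\qquad(y\in Q^\alpha,\ y'\in Q^{\alpha'},\ \alpha\ne\alpha').
\end{equation}

We first select \emph{centres}. If $s(x)=1$ for some $x\in Q$, we take $x$ as the only centre and set $F(x)=0$. Otherwise let $F$ be given by Lemma \ref{l:glue}. For $j=1,2,\dots$ consider the points with $s=r_j$ that lie outside the balls $B(x,s(x))$ of the centres already selected. Among them select a maximal family with mutual distances greater than $r_j$. The points that are never covered have $s=0$, and we add all of them as centres.

Distinct centres satisfy $d(x,x')>\max\{s(x),s(x')\}$. Assign each $y\in Q$ to a centre $x$ with $d(x,y)\le s(x)$, and put
\[
D(x)=B\big(\tfrac14F(x),\tfrac1{32}s(x)\big)\subset B(0,1).
\]
For points $y,y'$ assigned to distinct centres $x,x'$ we have
\[
\dist(D(x),D(x'))\ge\tfrac1{16}d(x,x')\ge\tfrac1{48}d(y,y').
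\]

A centre with $s(x)=0$ forms a piece by itself, with the ball $D(x)$. Now let $s=s(x)>0$. Since $x$ is not rich at $s$, the set $Q\cap B(x,s)$ is covered by fewer than $M$ balls of radius $\rho s+2\sigma^2s\le2\rho s$. So the points assigned to $x$ split into fewer than $M$ pieces of diameter at most $4\rho s$. On the other hand, $D(x)$ contains at least $c(n)\rho^{-n}$ balls of radius $4\rho s$ with mutual distances at least $\rho s$. By the choice of $\rho$, this number is at least $M$, and we give one of these balls to each piece. Points assigned to $x$ are at most $2s$ apart, so \eqref{e:sep} holds. This proves the claim.

Each piece with $t_\alpha>0$ satisfies the hypotheses of the theorem with $t_\alpha$ in place of $r_0$. We apply the rescaled claim to it, with $D^\alpha$ in place of $B(0,1)$, and continue indefinitely. Every $y\in Q$ determines nested balls that shrink to a point $\Xi(y)$. Two different points $y,y'$ are separated at some stage. Since \eqref{e:sep} is scale invariant, we obtain $|\Xi(y)-\Xi(y')|\ge c\,d(y,y')$ with the same $c$ at all stages. So $\Xi^{-1}$ is a Lipschitz map from $\Xi(Q)$ onto $Q$.
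\end{proof}

\section{L\'eger's integrand}\label{s:leger}
Let $2\le n<N$. If a measure deviates from a plane by $b$, then simplices with a nondegenerate base contribute only about $b^p$ to the integral in Theorem \ref{t:leger}. We show that nearly degenerate bases contribute at least a multiple of $b$. Constants in this section may depend on $N$ and $\lambda$.

\begin{lem}\label{l:leger}
For every $\lambda>0$ there are $\tau>0$ and $C$ with the following property. If $\mu$ is a measure on $B(0,1)\subset\R^N$ of mass at least $\lambda$, and $\mu(B(x,r))\le r^n$ for all balls, then
\[
\inf_P\int d(y,P)\dd\mu(y)\le C\mu^k(\mathcal T_\tau),\qquad
\mathcal T_\tau:=\{T:d(x_{n+1},\aff(x_0,\dots,x_n))\ge\tau\}.
\]
\end{lem}
\begin{proof}
The $\delta$-neighbourhood of an $(n-1)$-plane has mass at most $C\delta$. In particular, almost every $(n+1)$-tuple is affinely independent.

Suppose that the lemma fails. Then there are such measures $\mu_i$, with infima $b_i>0$, for which $\mu_i^k(\mathcal T_\tau)=o(b_i)$ for every $\tau>0$. A weak limit gives no mass to the affinely independent $k$-tuples, so it is supported in an $n$-plane. Hence $b_i\to0$. After a rigid motion, $\R^n\times\{0\}$ is an optimal plane and $\mu_i$ is supported in $B(0,3)$. We write $x=(x',x'')\in\R^n\times\R^{N-n}$.

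An $(n+1)$-tuple is \emph{$\alpha$-steep} if its affine hull has a direction $v\ne0$ with $|v''|\ge\alpha|v'|$.

I.\, \emph{For every $\alpha>0$, the $\alpha$-steep tuples have $\mu_i^{n+1}$-measure $o(b_i)$.}

The hull of an affinely independent steep tuple has a unit normal whose horizontal part has length at least $c(\alpha)$. So the points within $\tau$ of both the hull and $\R^n\times\{0\}$ lie within $C(\alpha)\tau$ of an $(n-1)$-plane. For small $\tau$ they have mass at most $\lambda/4$. Also, $\mu_i\{|x''|>\tau\}\to0$. So for large $i$, a set of points $x_{n+1}$ of mass at least $\lambda/2$ completes the tuple to an element of $\mathcal T_\tau$. This proves I.

II.\, \emph{There is a constant $A$ with $\int_{\{|y''|\ge Ab_i\}}|y''|\dd\mu_i(y)=o(b_i)$.}

Let $S=\{|x''|\le2b_i/\lambda\}$, so that $\mu_i(S)\ge\lambda/2$. Let $A\ge4/\lambda$ and $h=|y''|\ge Ab_i$. By I, it suffices to find a set of $(x_1,\dots,x_n)\in S^n$ of measure at least $ch$ for which $(y,x_1,\dots,x_n)$ is $\alpha$-steep, with a fixed $\alpha$. If $h\ge h_0$, where $h_0$ is a small constant chosen below, all of $S^n$ will do, with $v=y-x_1$.

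Let $h<h_0$. Let $V\subset\R^n$ be a uniformly random hyperplane through $y'$, and put $S_V=\{x\in S:d(x',V)\le h\}$. The expectation of $\mu_i(S_V)$ is at least $ch$, and always $\mu_i(S_V)\le Ch$. So $\mu_i(S_V)\ge ch$ with probability at least $c$. The points of $S_V$ whose projection to $V$ lies within $h_0$ of a given $(n-2)$-plane have mass at most $Ch_0h$. Fix $h_0$ small and choose $x_1,\dots,x_n$ one after another. For each such $V$ we find a subset of $S_V^n$ of measure at least $ch^n$ on which the projections to $V$ span an $(n-1)$-simplex of volume at least $c$.

A given tuple occurs in this way with probability at most $Ch^{n-1}$, since it determines the normal of $V$ up to sign and an error $Ch$. So the tuples that occur have measure at least $ch$. For each of them, $y'=\sum a_jx_j'+O(h)$ with bounded coefficients and $\sum a_j=1$. The vector $v=y-\sum a_jx_j$ satisfies $|v'|\le Ch$, and $|v''|\ge h-Cb_i\ge h/2$ if $A$ is large. This proves II.

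Let $\nu_i$ be the image of $\mu_i|_{\{|x''|<Ab_i\}}$ under $x\mapsto(x',x''/b_i)$. We may assume that $\nu_i\to\nu$ weakly.

III.\, \emph{The measure $\nu$ is carried by the graph of an affine map $w:\R^n\to\R^{N-n}$.}

For a continuous function $\phi$, project $\phi\nu_i$ to $\R^n$ and convolve with the normalised indicator function of $B(0,b_i)$. By the growth condition, the resulting functions $u_{i,\phi}$ are bounded uniformly in $i$. They converge weakly in $L^2$ to the density of the projection of $\phi\nu$. In particular, $\nu$ disintegrates as $u(x')\dd x'\otimes\nu_{x'}$ with bounded $u$ and probability measures $\nu_{x'}$.

Let $\mathrm dV$ be the invariant measure on the affine hyperplanes of $\R^n$. Let $\omega$ be the density of one coordinate of a uniform point in the unit ball of $\R^n$. Put
\[
\nu_{i,V}=b_i^{-1}\omega\big(d(x',V)/b_i\big)\,\nu_i,\qquad\nu_V=u\,\cH^{n-1}|_V\otimes\nu_{x'} .
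\]
Then $\int\phi\dd\nu_{i,V}=\int_Vu_{i,\phi}\dd\cH^{n-1}$ is the Radon transform of $u_{i,\phi}$. The Radon transform $\mathcal R$ is compact from $L^2(B(0,4))$ to $L^2(\mathrm dV)$, because $\mathcal R^*\mathcal R$ has the kernel $c|x-y|^{-1}$ and $n\ge2$. Using a countable dense set of functions $\phi$, we pass to a subsequence with $\nu_{i,V}\to\nu_V$ weakly for almost every $V$.

Let $\Omega$ be the open set of affinely independent tuples $(x_0,\dots,x_n)$ in $\R^N$ for which $x_1',\dots,x_n'$ are affinely independent as well. Let $\Omega'\Subset\Omega$ be open. Consider a tuple in $\Omega'$ with all $x_j'$ within $b_i$ of some $V$, where $i$ is large. Then $x_0'=\sum_{j\ge1}a_jx_j'+O(b_i)$ with bounded coefficients and $\sum a_j=1$, while $|x_0-\sum a_jx_j|\ge c(\Omega')$. So in the original coordinates the tuple is $\alpha$-steep, with $\alpha=\alpha(\Omega')$. The hyperplanes $V$ that are possible for a given tuple have measure $O(b_i^n)$. By I,
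\[
\int\nu_{i,V}^{n+1}(\Omega')\dd V\le C(\Omega')\,b_i^{-(n+1)}\,b_i^n\,o(b_i)\longrightarrow0 .
\]
Fatou's lemma gives $\nu_V^{n+1}(\Omega)=0$ for almost every $V$. So almost every $\nu_V$ is carried by the graph of an affine map on $V$.

It follows that $\nu$ is carried by the graph of a measurable map $w$ on $D=\{u>0\}$. Moreover, on almost every line, $w$ agrees almost everywhere in $D$ with an affine map. In particular, $w$ has approximate partial derivatives almost everywhere in $D$, with respect to a suitable basis. By \cite[3.1.4, 3.1.8]{Federer}, it agrees with a Lipschitz map $\tilde w$ on a set $D'\subset D$ of positive measure. For almost every $(\xi,\zeta)\in D'\times D$, the map $\tilde w$ is differentiable at $\xi$, and $\xi$ is a density point of $D'$ on the line through $\xi$ and $\zeta$. Therefore
\[
w(\zeta)=\tilde w(\xi)+D\tilde w(\xi)(\zeta-\xi)
\]
for almost all such pairs. Fixing a typical $\xi$ proves III.

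Finally, let $P_i$ be the graph of the affine map $b_iw$. By II and III,
\[
b_i\le\int d(y,P_i)\dd\mu_i\le b_i\int|x''-w(x')|\dd\nu_i+C(w)\int_{\{|y''|\ge Ab_i\}}|y''|\dd\mu_i=o(b_i),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:leger}]
By the upper density bound, almost all of $E$ is a countable union of Borel sets $E'$ such that a positive multiple $\mu$ of $\cH^n|_{E'}$ satisfies $\mu(B(x,r))\le r^n$ for all balls. We have $\Theta^*>0$ $\mu$-almost everywhere.

Let $\lambda>0$ and $\theta(x,r)\ge\lambda$. Apply Lemma \ref{l:leger} to the rescaled restriction of $\mu$ to $B(x,r)$. An optimal plane passes within distance $Cr$ of $x$, so
\[
\beta(x,r)^2\le Cr^{-nk}\mu^k\{T\in B(x,r)^k:d(x_{n+1},\aff(x_0,\dots,x_n))\ge\tau r\}.
\]
A tuple $T$ occurs here only if $\frac12\diam T\le r\le\tau^{-1}\diam T$, if $x\in B(x_0,r)$, and if the height of $x_{n+1}$ is at least $\frac\tau2\diam T$. By Fubini's theorem and the hypothesis,
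\[
\int\!\!\int_0^\infty\beta(x,r)^2\,\one_{\{\theta(x,r)\ge\lambda\}}\frac{\dd r}r\dd\mu(x)<\infty\qquad\text{for every }\lambda>0 .
\]

Now fix $\lambda\in(0,1)$ and use Lemma \ref{l:converse} with $S=\{x:\mu(B(x,r/\lambda))\ge\lambda(r/2)^n\}$. This set contains the first vertex of every $\lambda$-dense tuple with $r/2<\diam T\le r$. If $d(z,S)\le r$, then $\theta(z,3r/\lambda)\ge c$. Also $\beta(z,2r)\le C\beta(z,3r/\lambda)$ and $\theta\le1$. Integrating against $\mathrm dr/r$, we see that $\kappa_0$ is integrable over the $\lambda$-dense tuples. By Theorem \ref{t:main}, $E'$ is $n$-rectifiable.

The last assertion follows because L\'eger's integrand dominates the one with $p=n+1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} J.~Azzam and X.~Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. \textbf{25} (2015), 1371--1412.
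\bibitem{BS1} M.~Badger and R.~Schul, \emph{Multiscale analysis of $1$-rectifiable measures: necessary conditions}, Math. Ann. \textbf{361} (2015), 1055--1072.
\bibitem{BS2} M.~Badger and R.~Schul, \emph{Multiscale analysis of $1$-rectifiable measures II: characterizations}, arXiv:1602.03823.
\bibitem{BS3} M.~Badger and R.~Schul, \emph{Square packings and rectifiable doubling measures}, arXiv:2309.01283.
\bibitem{BCT} J.~Bennett, A.~Carbery and T.~Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.
\bibitem{Blum} L.~M. Blumenthal, \emph{Theory and applications of distance geometry}, Clarendon Press, Oxford, 1953.
\bibitem{CC} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.
\bibitem{DS} G.~David and S.~Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque \textbf{193} (1991).
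\bibitem{DT} G.~David and T.~Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. \textbf{215} (2012).
\bibitem{ENV} N.~Edelen, A.~Naber and D.~Valtorta, \emph{Quantitative Reifenberg theorem for measures}, arXiv:1612.08052.
\bibitem{FV} K.~F\"assler and I.~Y. Violo, \emph{On various Carleson-type geometric lemmas and uniform rectifiability in metric spaces: Part 1}, arXiv:2310.10519.
\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, New York, 1969.
\bibitem{Goering} M.~Goering, \emph{Characterizations of countably $n$-rectifiable Radon measures by higher-dimensional Menger curvatures}, Real Anal. Exchange \textbf{46} (2021), 1--36.
\bibitem{Hahlomaa} I.~Hahlomaa, \emph{Menger curvature and rectifiability in metric spaces}, Adv. Math. \textbf{219} (2008), 1894--1915; arXiv:1212.0700.
\bibitem{Howroyd} J.~D. Howroyd, \emph{On dimension and on the existence of sets of finite positive Hausdorff measure}, Proc. London Math. Soc. (3) \textbf{70} (1995), 581--604.
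\bibitem{Kol} S.~Kolasi\'nski, \emph{Estimating discrete curvatures in terms of beta numbers}, arXiv:1605.00939.
\bibitem{Leger} J.~C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math. (2) \textbf{149} (1999), 831--869.
\bibitem{LW2} G.~Lerman and J.~T. Whitehouse, \emph{High-dimensional Menger-type curvatures. Part II: $d$-separation and a menagerie of curvatures}, Constr. Approx. \textbf{30} (2009), 325--360.
\bibitem{Meurer} M.~Meurer, \emph{Integral Menger curvature and rectifiability of $n$-dimensional Borel sets in Euclidean $N$-space}, Trans. Amer. Math. Soc. \textbf{370} (2018); numbering as in arXiv:1510.04523.
\bibitem{Schwarz} G.~W. Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology \textbf{14} (1975), 63--68.
\bibitem{Tolsa} X.~Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part I}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 3643--3665.
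\bibitem{Violo} I.~Y. Violo, \emph{A remark on two notions of flatness for sets in the Euclidean space}, arXiv:2102.12910.
\bibitem{Zyg} A.~Zygmund, \emph{Trigonometric series}, Vol.~I, 2nd ed., Cambridge University Press, 1959.
\end{thebibliography}

\end{document}
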